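\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[in]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Notation and conventions}
\numberwithin{equation}{thm}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
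\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}

\begin{document}

\title{NORM MAPS FOR $R$-EQUIVALENCE ON SIMPLY CONNECTED GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a semisimple simply connected group $G$ over a field $K$, the classical formulas for $G(K)/R$ all come with norm maps. We prove that such maps do not exist in general. In every characteristic other than $2$, we construct a group $G$ of type $E_8$, a quadratic extension $L/K$, and a point $g\in G(L)$ such that $g\bar g$ is not $R$-equivalent to any $K$-point, even modulo commutators. We detect $R$-equivalence classes with Newton polytopes. Anisotropy lets us deform every $K$-point into a coset of a torus, where a divisibility property of the $E_8$ lattice gives the obstruction. As a consequence, in characteristic $0$ the sheaf of $\bA^1$-connected components of a simply connected group need not have transfers.
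\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected linear algebraic group over a field $K$. The points of $G(K)$ that are joined to $1$ by a rational curve defined over $K$ form a normal subgroup, and the quotient $G(K)/R$ is the group of $R$-equivalence classes. For simply connected groups, it generalizes the reduced Whitehead group $SK_1$ of a central simple algebra. Much of the theory of $SK_1$ rests on its norm maps for finite field extensions, and norm maps also underlie the computation of $G(K)/R$ for spinor groups by Chernousov and Merkurjev \cite{CM01}. The general existence problem is the following.

\begin{question}\label{Q}
Let $G$ be a semisimple simply connected $K$-group. Are there maps
\[
N_{L/K}\colon G(L)/R\to G(K)/R
\]
for finite separable extensions $L/K$ such that, when $L/K$ is Galois, the image of $N_{L/K}(g)$ in $G(L)/R$ is the product of the Galois conjugates of $g$?
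\end{question}

It is not known whether $G(L)/R$ is always abelian, so the weakest form of the question asks for this identity in the abelianization. We show that even this form has a negative answer.

\begin{thm}\label{main}
For every field $k_0$ of characteristic not $2$, there are a finitely generated field extension $K/k_0$, a quadratic field extension $L/K$, a $K$-group $G$ of type $E_8$, a point $g\in G(L)$ with conjugate $\bar g$, and a homomorphism $\Theta\colon G(L)/R\to\{\pm1\}$ such that
\[
\Theta(G(K))=1\qquad\text{and}\qquad \Theta(g\bar g)=-1.
\]
In particular, $g\bar g$ is not $R$-equivalent over $L$ to any point of $G(K)$.
\end{thm}

The earlier results around Question \ref{Q} are positive.
\begin{itemize}
\item[(i)] For a torus $T$, Colliot-Th\'el\`ene and Sansuc \cite{CTS77} identified $T(K)/R$ with the first cohomology group of a flasque torus. The norm is the corestriction.
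\item[(ii)] For $G=\mathrm{SL}_1(D)$, Voskresenski\u{\i} identified $G(K)/R$ with $SK_1(D)$, see \cite{Vos98}. This group can be nontrivial by Platonov \cite{Pla76}, and it inherits norms from $K_1$.
\item[(iii)] For special unitary groups, Chernousov and Merkurjev \cite{CM98} identified $G(K)/R$ with the reduced unitary Whitehead group, which has norms as well.
\item[(iv)] For the spinor group of a quadratic form with quadric $Q$, they identified $G(K)/R$ with the kernel of $A_0(Q,K_1)\to K^\times$ in \cite{CM01}. The norm is the pushforward of cycles.
\item[(v)] For $G$ isotropic, absolutely almost simple and simply connected, $G(K)/R$ is the Whitehead group of the Kneser--Tits problem. It vanishes over global fields, see \cite{Gil09}. For fields of cohomological dimension at most $2$, see \cite{Ces26}.
\item[(vi)] The \emph{norm principle} asks whether the image of $G$ in a torus is stable under norms. It was proved for $R$-trivial points by Gille \cite{Gil97} and Merkurjev \cite{Mer96}, and for reductive groups without factors of type $D_n$, $E_6$, $E_7$ by Barquero and Merkurjev \cite{BM02}. Scavia \cite{Sca26} recently allowed factors of type $D_n$ that come from quadratic forms.
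\end{itemize}
A simply connected semisimple group has no nontrivial homomorphism to a torus and no nontrivial central covering, so the invariants used in (vi) are not available for Theorem \ref{main}. We construct a different one from a subgroup $\Gamma$ of order $2^{10}$ in $E_8$. The center of $\Gamma$ contains the Jordan subgroup $(\bZ/2)^5$ of Alekseevski\u{\i} and Thompson (\cite{Ale74}, \cite{Tho76}). We study $\Gamma$ and its action on certain maximal tori in \S\ref{sec:group}, and in \S\ref{sec:sp} we deduce the following.

\begin{prop}[Theorem \ref{sp}]
For the form $G_0$ of $E_8$ obtained by twisting with a generic $\Gamma$-torsor over a field $F$, there is a surjective homomorphism $G_0(F)/R\to(\bZ/2)^5$.
\end{prop}

The idea of detecting classes by reduction at a valuation is Platonov's \cite{Pla76}. Here the invariance under $R$-equivalence is checked along the edges of a Newton polytope.

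The group $G$ and the point $g$ are defined in \S\ref{sec:red}. The point $g$ is a generic $L$-point of a coset of a maximal $K$-torus of $G$. Since $G$ is anisotropic, every $K$-point of $G$ can be deformed into some coset of this torus. We then remove its poles with norms of cocharacters, in the manner of \cite{CTS77}. What remains is an affine map of tori, and in \S\ref{sec:final} we show that its linear part is divisible by the Gaussian prime $1+i$. This separates it from $g\bar g$. Finally, \S\ref{sec:appl} gives consequences for zero-cycles and for $\bA^1$-connected components.

\begin{conv}\label{conv}
From now on, $k$ is an algebraically closed field of characteristic not $2$, and $H$ is the simple $k$-group of type $E_8$. We write centralizers as $Z_H(-)$. For a torus $T$ with cocharacter lattice $\Lambda$, we identify $\End(T)$ with $\End(\Lambda)$ and write this ring additively. The divisor of a rational map $\eta$ from a smooth variety to $T$ is the sum $\dv(\eta)=\sum_D\lambda_D\otimes D$ over prime divisors, where $\langle\lambda_D,\mu\rangle=\mathrm{ord}_D(\mu\circ\eta)$ for all characters $\mu$.

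Let a linear algebraic group $\Delta$ act on an irreducible variety $X$, and on $H$ by conjugation through a homomorphism $\Delta\to H$. We write $H(k(X))^\Delta$ for the group of equivariant rational maps $X\dashrightarrow H$. Two of them are \emph{homotopic} if they are the restrictions to $X\times\{0\}$ and $X\times\{1\}$ of an equivariant rational map $X\times\bA^1\dashrightarrow H$ that is defined at the generic points of these divisors. The action on $\bA^1$ is trivial. The maps homotopic to $1$ form a normal subgroup, whose cosets are the homotopy classes.

If $X$ is generically a $\Delta$-torsor over $K=k(X)^\Delta$ and $G$ is the twist of $H$ by this torsor, then $G(K)=H(k(X))^\Delta$ by descent, and homotopy is $R$-equivalence.
\end{conv}

\section{A finite subgroup and its tori}\label{sec:group}

In this section we define $\Gamma$ and establish the facts about lattices on which the proof depends.

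\begin{constr}
Let $V=\bF_2^4$, with coordinates $u_1,\dots,u_4$. The \emph{weight} $|f|$ of a function $f\colon V\to\bF_2$ is the cardinality of its support, and we set $\langle f,h\rangle=\sum_uf(u)h(u)\in\bF_2$. Let $\cL\subset\cQ$ be the spaces of functions of degree at most $1$ and at most $2$. They have dimensions $5$ and $11$, and $\cQ^\perp=\cL$. Put
\[
q=u_1u_2+u_3u_4\qquad\text{and}\qquad \cQ_0=\{f\in\cQ:\langle f,q\rangle=0\}.
\]
Then $|q|=6$ and $\cQ_0^\perp=\cL\cup(q+\cL)\subset\cQ_0$. The elements of $\cL$ have weight $0$, $8$ or $16$. Those of $q+\cL$ are translates of $q$ or of $q+1$, so they have weight $6$ or $10$. Hence
\begin{equation}\label{wt4}
\text{$\cQ_0^\perp$ contains no function of weight $4$.}
\end{equation}

Let $\Spin_{16}$ be the spinor group of the quadratic space with orthonormal basis $(e_u)_{u\in V}$. The subsystem $D_8\subset E_8$ gives a homomorphism $\Spin_{16}\to H$ whose kernel is generated by one of $\pm\prod_ue_u$. Under it,
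\[
\textstyle\mathfrak h=\mathrm{Lie}(H)=\bigwedge^2k^{16}\oplus\Sigma,
\]
where $\Sigma$ is a half-spin representation, of dimension $128$. Let $w\in H$ be the image of $-1$. For $f$ of even weight, let $e_f\in H$ be the image of the product, in some order, of the $e_u$ with $f(u)=1$. The Clifford relations give
\begin{equation}\label{cliff}
e_fe_h\in\{1,w\}\,e_{f+h},\qquad [e_f,e_h]=w^{\langle f,h\rangle},\qquad e_f^2=w^{|f|/2}.
\end{equation}
We define
\[
\Gamma=\{e_f,we_f: f\in\cQ_0\},\qquad A=\{e_f,we_f: f\in\cL\},\qquad x=e_q.
\]
The quotient $\Gamma/\langle w\rangle$ is $\cQ_0$ modulo the constant functions, so $|\Gamma|=2^{10}$. Moreover, $A\simeq(\bZ/2)^5$, we have $x^2=w$, and the center of $\Gamma$ is $\langle A,x\rangle$. Choose a complement of $A/\langle w\rangle$ in $\Gamma/\langle w\rangle$ that contains the class of $x$, and let $P\subset\Gamma$ be its preimage. The group $P$ has order $64$ and center $\langle x\rangle$.
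\end{constr}

\begin{lemma}\label{centr}\hfill
\begin{enumerate}[label={\upshape(\alph*)}]
\item The group $Z_H(A)$ is finite, and no proper parabolic subgroup of $H$ contains $A$.
\item For a nontrivial character $\chi$ of $A$, the group $T_\chi=Z_H(\ker\chi)^0$ is a maximal torus. It contains $\ker\chi$, it is normalized by $\Gamma$, and $A\setminus\ker\chi$ acts on it by inversion.
\item We have $Z_H(\Gamma)=\langle A,x\rangle$. In particular, $Z_H(\Gamma)/\langle w\rangle\simeq(\bZ/2)^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every nontrivial element of $A$ has a fixed space of dimension $120$ in $\mathfrak h$. For $w$ this is clear. Any other such element $b$ comes from a function of weight $8$, so it fixes a space of dimension $28+28$ in $\bigwedge^2k^{16}$. It is conjugate to $wb$ under $\Spin_{16}$, so it fixes a space of dimension $64$ in $\Sigma$. Thus the weight spaces of $A$ satisfy $\sum_\chi\chi(b)\dim\mathfrak h_\chi=-8$ for all $b\neq1$. By orthogonality of characters,
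\[
\dim\mathfrak h^A=(248-31\cdot8)/32=0\qquad\text{and}\qquad\dim\mathfrak h_\chi=(248+8)/32=8\quad\text{for $\chi\ne1$}.
\]
So $Z_H(A)$ is finite. A finite $2$-subgroup of a proper parabolic subgroup lies in a Levi subgroup, whose center is infinite. This proves (a).

The group $T_\chi$ is reductive by \cite[Thm.~2.1]{PY02}, and its Lie algebra is $\mathfrak h_\chi$. This algebra is abelian because $[\mathfrak h_\chi,\mathfrak h_\chi]\subset\mathfrak h^A$. Hence $T_\chi$ is a torus of dimension $8$. It is its own centralizer, so it contains $\ker\chi$, and it is normalized by $\Gamma$ because $A$ is central in $\Gamma$. An element of $A\setminus\ker\chi$ acts on it as an involution with finitely many fixed points, hence by inversion. This proves (b).

The centralizer of $w$ is connected by \cite[Thm.~8.1]{Ste68}, so it is the image of $\Spin_{16}$. Suppose that $z\in\Spin_{16}$ maps into $Z_H(\Gamma)$. Its image in $\mathrm{SO}_{16}$ commutes up to sign with the matrices $\mathrm{diag}((-1)^{f(u)})$ for $f\in\cQ_0$. It therefore permutes the lines $ke_u$, by a permutation $u\mapsto u'$ such that $f(u)+f(u')$ is independent of $u$ for each $f\in\cQ_0$. Taking $f\in\cL$, we see that $u'=u+v$ for a fixed $v$. If $v\neq0$, then the union of two distinct pairs $\{u,u+v\}$ contradicts \eqref{wt4}. So $z$ acts diagonally, and its image in $H$ is $e_h$ or $we_h$ for some $h$ of even weight. By \eqref{cliff}, we have $h\in\cQ_0^\perp$, which proves (c).
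\end{proof}

The cocharacter lattice $\Lambda_\chi$ of $T_\chi$ is the $E_8$ lattice. It is even and unimodular, $\Gamma$ acts on it by isometries, and we identify it with its dual. If $\chi(w)=-1$, then $\Gamma=\ker\chi\times P$ and $x^2=-1$ on $\Lambda_\chi$. In that case $\Lambda_\chi$ is free of rank $4$ over the ring of Gaussian integers $\bZ[x]\subset\End(\Lambda_\chi)$.

\begin{prop}\label{lattice}
Suppose that $\chi(w)=-1$ and put $\Lambda=\Lambda_\chi$. Let $S\subset P$ be a subgroup with $w\notin S$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item The kernel of $1-x\colon T_\chi\to T_\chi$ is $\ker\chi$, and $P$ acts trivially on $\Lambda/(1-x)\Lambda$.
\item The action of $P$ on $\Lambda$ is faithful and $\End_P(\Lambda)=\bZ[x]$. The group $S$ is elementary abelian of order at most $4$, and $\rk\Lambda^S=8/|S|$.
\item The group $H^1(S,\Lambda)$ is killed by $1-x$.
\item For $\lambda,\mu\in\Lambda^S$, the endomorphism $\sum_{\gamma\in P/S}\gamma\lambda\otimes\gamma\mu$ of $\Lambda$ lies in $4\bZ[x]$.
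\end{enumerate}
\end{prop}

\begin{proof}
(a) The kernel of $1-x$ has order $16$ and contains $\ker\chi$, so the two are equal. As a $P$-module it is isomorphic to $\Lambda/(1-x)\Lambda$, and $P$ centralizes $\ker\chi$.

(b) A noncentral element $\gamma\in P$ is conjugate to $w\gamma$, so it has trace $0$ on $\Lambda$. The same holds for $x^{\pm1}$. Hence the action is faithful, and $\End_P(\Lambda)$ has rank $(8^2+8^2)/64=2$. It contains the maximal order $\bZ[x]$, so it equals $\bZ[x]$. All squares in $P$ lie in $\{1,w\}$, so $S$ is elementary abelian. The traces show that $\rk\Lambda^S=8/|S|$. This rank is even because $\Lambda^S$ is a $\bZ[x]$-module, so $|S|\le4$.

(c) We may assume that $S\neq1$. By (a) and the cohomology sequence for multiplication by $1-x$, the subgroup of $H^1(S,\Lambda)$ killed by $1-x$ has order
\[
16/[\Lambda^S:(1-x)\Lambda^S]=\begin{cases}4&\text{if }|S|=2,\\ 8&\text{if }|S|=4.\end{cases}
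\]
It remains to bound $|H^1(S,\Lambda)|$ by the same numbers. For an involution $n$ of a lattice $M$ with eigenlattices $M^\pm$, we have $H^1(\langle n\rangle,M)=M^-/(1-n)M$. The map $1-n$ identifies $M/(M^+\oplus M^-)$ with $(1-n)M/2M^-$, so
\[
|H^1(\langle n\rangle,M)|=2^{\rk M^-}/[M:M^+\oplus M^-].
\]

Let $1\neq n\in S$ and take $M=\Lambda$. By unimodularity, the index is $\det\Lambda^{\langle n\rangle}$. An even positive definite lattice of rank $4$ has determinant at least $4$, since Hermite's constant in rank $4$ is $\sqrt2$ (see \cite[Ch.~1]{CS99}). Hence $|H^1(\langle n\rangle,\Lambda)|\le4$. By the lower bound, equality holds and $\det\Lambda^{\langle n\rangle}=4$.

If $S=\langle n,n'\rangle$ has order $4$, take $M=\Lambda^{\langle n\rangle}$ with the involution $n'$. Its eigenlattices are even of rank $2$, so each has determinant at least $3$. As $\det M=4$, the index is at least $2$ and $|H^1(\langle n'\rangle,M)|\le2$. Inflation-restriction now gives $|H^1(S,\Lambda)|\le8$.

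(d) By (b), the endomorphism equals $m+m'x$ with $m,m'\in\bZ$. Taking traces, we get
\[
8m=[P:S]\,\langle\lambda,\mu\rangle\qquad\text{and}\qquad 8m'=[P:S]\,\langle x^{-1}\lambda,\mu\rangle.
\]
If $|S|\le2$, then $32$ divides $[P:S]$ and we are done. If $|S|=4$, then $[P:S]=16$ and $\Lambda^S=\bZ\nu\oplus\bZ x\nu$ for some $\nu$. This basis is orthogonal and $\Lambda$ is even, so both pairings are even.
\end{proof}

\begin{lemma}\label{orbit}
Let $\chi$ be any nontrivial character of $A$ and let $0\ne\lambda\in\Lambda_\chi$. If $O$ is a set of representatives of the orbit $\Gamma\lambda$ modulo $\pm1$, then
\[
\textstyle\prod_{\mu\in O}\mu(-1)\in\{1,w\}.
\]
\end{lemma}

\begin{proof}
The product depends only on $\sum_{\mu\in O}\mu$ modulo $2\Lambda_\chi$, so it is independent of $O$.

Suppose that $\chi(w)=-1$. By Proposition \ref{lattice}(b), the stabilizer of $\{\pm\lambda\}$ in $P$ has order at most $8$. It contains $w$, so it is normal with quotient $(\bZ/2)^r$ for some $r\geq3$. Lifting a basis of this quotient to $\gamma_1,\dots,\gamma_r$, we may take the sum to be $(1+\gamma_1)\cdots(1+\gamma_r)\lambda$. By Proposition \ref{lattice}(a), each $1+\gamma_i$ maps $\Lambda_\chi$ into $(1-x)\Lambda_\chi$. The sum therefore lies in $(1-x)^2\Lambda_\chi=2\Lambda_\chi$.

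Suppose that $\chi(w)=1$. There is a $v\ne0$ in $V$ with $\chi(e_f)=(-1)^{f(0)+f(v)}$ for $f\in\cL$. The eight vectors $e_u\wedge e_{u+v}$ span $\mathfrak h_\chi$, so $T_\chi$ is the image of the standard maximal torus of $\Spin_{16}$ attached to the pairs $j=\{u,u+v\}$. In the standard basis $(\epsilon_j)$ of $\Lambda_\chi\otimes\bQ$, we have
\[
\Lambda_\chi\cap\bQ\epsilon_j=2\bZ\epsilon_j\qquad\text{and}\qquad(2\epsilon_j)(-1)=w.
\]
The group $\Gamma$ acts on $\epsilon_j$ through the character $e_f\mapsto(-1)^{f(u)+f(u+v)}$. These eight characters restrict to $\chi$ on $A$, and they are distinct by \eqref{wt4}. Choose $j$ such that $\lambda$ has a nonzero $\epsilon_j$-coordinate, and let $\Gamma_j$ be the kernel of the $j$th character. We may take $O=\Gamma_j\lambda$. The sum is then fixed by $\Gamma_j$, so it lies in $\Lambda_\chi\cap\bQ\epsilon_j$.
\end{proof}

\section{Specialization of $R$-equivalence classes}\label{sec:sp}

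We now construct the invariant. Let $\chi_1,\dots,\chi_5$ be a basis of the character group of $A$, and put $U_i=\mathrm{Ind}_A^\Gamma\chi_i$. The representation $U=\bigoplus U_i$ is faithful. Put
\[
E=k(U),\qquad F=E^\Gamma,\qquad\textstyle\kappa=k(\prod_i\bP(U_i)).
\]
If $t_i$ is a nonzero linear form on $U_i$, then $E=\kappa(t_1,\dots,t_5)$. The group $\Gamma$ preserves $\kappa$ and each line $\kappa t_i$. Its central subgroup $A$ acts trivially on $\kappa$ and by characters on the $t_i$. Let $G_0$ be the twist of $H$ by $E/F$, so that $G_0(F)=H(E)^\Gamma\supset Z_H(\Gamma)$.

\begin{thm}\label{sp}
There is a homomorphism
\[
\spe\colon G_0(F)/R\to Z_H(\Gamma)/\langle w\rangle
\]
that sends the class of each $b\in Z_H(\Gamma)$ to $b\langle w\rangle$.
\end{thm}

We first treat one variable.

\begin{lemma}\label{edge}
Extend the action of $\Gamma$ on $\kappa$ to a rational function field $\kappa(z)$ so that the line $\kappa z$ is stable. If $h\in H(\kappa(z))^\Gamma$ is regular at $z=0$ and $z=\infty$ and $h(0)=1$, then $h(\infty)\in\{1,w\}$.
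\end{lemma}

\begin{proof}
The group $A$ acts on $z$ through a character $\chi$. Since $\ker\chi$ acts trivially on $\kappa(z)$, the curve $h$ lies in $Z_H(\ker\chi)$. As $h(0)=1$, it lies in the identity component. If $\chi=1$, then $h=1$ by Lemma \ref{centr}(a).

Otherwise $h\in T_\chi(\kappa(z))$. Over an algebraic closure $\bar\kappa$, write
\[
\textstyle h(z)=\prod_{c\in\bar\kappa^\times}\lambda_c(1-z/c),\qquad\lambda_c\in\Lambda_\chi.
\]
Invariance under $A$ means that $h(-z)=h(z)^{-1}$, that is, $\lambda_{-c}=-\lambda_c$. Grouping $c$ with $-c$, we find
\[
\textstyle h(\infty)=\prod_{\{c,-c\}}\lambda_c(-1)=\prod_{\{\lambda,-\lambda\}}\lambda(-1)^{n(\lambda)},
\]
where $\lambda\neq0$ and $n(\lambda)$ is the number of $c$ with $\lambda_c=\lambda$. Each $\gamma\in\Gamma$ extends to an automorphism of $\bar\kappa(z)$ that preserves $\bar\kappa$. Since $h$ is invariant, this automorphism carries the points with $\lambda_c=\lambda$ bijectively onto those with $\lambda_c=\gamma\lambda$. So $n(\gamma\lambda)=n(\lambda)$, and Lemma \ref{orbit} applies.
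\end{proof}

\begin{proof}[Proof of Theorem \ref{sp}]
Let $\ov H$ be the wonderful compactification of $H$, see \cite[Ch.~6]{BK05}. It is a projective $(H\times H)$-variety, and every boundary orbit maps equivariantly to a product $H/Q\times H/Q^-$ for a proper parabolic subgroup $Q$. By Lemma \ref{centr}(a), the conjugation action of $A$ has no fixed point on the boundary. So its fixed locus in $\ov H$ is the finite set $Z_H(A)$. We embed $\ov H$ equivariantly into the projective space of a representation.

Let $s$ be a further variable, fixed by $\Gamma$, and let $y\in H(E(s))^\Gamma$. Represent $y$ by a vector
\[
\textstyle\mathbf p=\sum_{m\in\bZ^6}\mathbf p_m\,t_1^{m_1}\cdots t_5^{m_5}s^{m_6}
\]
with coprime coordinates in $\kappa[t_1,\dots,t_5,s]$. By coprimality, $\gamma\mathbf p\in\kappa^\times\mathbf p$ for all $\gamma\in\Gamma$. Since $\Gamma$ preserves the grading by $\bZ^6$, the same holds for every partial sum of $\mathbf p$.

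Let $\mathcal N$ be the convex hull of the $m$ with $\mathbf p_m\ne0$. For a face $\Phi$ of $\mathcal N$, the partial sum over $\Phi$ is, projectively, the limit of $\mathbf p$ under a one-parameter rescaling of the six variables. So it defines a point $y_\Phi\in\ov H(E(s))^\Gamma$.

If $\Phi=\{v\}$ is a vertex, then $y_v\in\ov H(\kappa)$. As $A$ acts trivially on $\kappa$, the point $y_v$ lies in $Z_H(A)$. It is thus a $k$-point, and $y_v\in Z_H(\Gamma)$.

If $\Phi$ is an edge from $v$ to $v'$, let $z$ be the primitive Laurent monomial in the direction $v'-v$. Then $y_\Phi\in\ov H(\kappa(z))$ takes the values $y_v$ and $y_{v'}$ at $z=0$ and $z=\infty$. These values lie in $H$, so Lemma \ref{edge} applies to $y_v^{-1}y_\Phi$ and gives $y_v^{-1}y_{v'}\in\{1,w\}$. The edge graph of a polytope is connected, so
\begin{equation}\label{vertices}
\text{the class of $y_v$ in $Z_H(\Gamma)/\langle w\rangle$ is independent of the vertex $v$.}
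\end{equation}

Let $\mathcal O\subset E$ be the ring of the lexicographic valuation in $t_1,\dots,t_5$; its residue field is $\kappa$. For $y\in H(E)^\Gamma$, the reduction of $y\in\ov H(\mathcal O)$ is $y_v$, where $v$ is the lexicographically smallest vertex. Hence $H(E)^\Gamma\subset H(\mathcal O)$, and reduction is a homomorphism $H(E)^\Gamma\to Z_H(\Gamma)$ that is the identity on $Z_H(\Gamma)$.

Finally, let $y\in H(E(s))^\Gamma$ be regular at $s=0$ and $s=\infty$. Then $y(0)$ and $y(\infty)$ are attached to the faces of $\mathcal N$ on which $m_6$ is minimal and maximal. Their reductions are attached to vertices of $\mathcal N$, so they agree modulo $w$ by \eqref{vertices}. Thus reduction modulo $w$ factors through $R$-equivalence.
\end{proof}

The theorem lets us evaluate an equivariant rational map at a fixed point, even if the map is not defined there.

\begin{prop}\label{ev}
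Let $W$ be a representation of $\Gamma$, let $Y$ be a torus on which $\Gamma$ acts by automorphisms, and put $X=W\times Y$. For each $p\in Y(k)^\Gamma$, there is a homomorphism
\[
\ev_p\colon H(k(X))^\Gamma\to Z_H(\Gamma)/\langle w\rangle
\]
that is constant on homotopy classes and satisfies $\ev_p(y)=\spe(y(\omega,p))$ for every $\omega\in W(E)^\Gamma$ such that $y$ is defined at $(\omega,p)$.
\end{prop}

\begin{proof}
The twist $X_0$ of $X$ by $E/F$ is the product of an $F$-vector space and an $F$-torus, and $y$ descends to a rational map $X_0\dashrightarrow G_0$. As $X_0$ is a unirational group over an infinite field, each $R$-equivalence class in $X_0(F)$ is Zariski dense. Choose a point $p'$ in the class of $(0,p)$ at which $y$ is defined, and set $\ev_p(y)=\spe(y(p'))$.

In an algebraic group, two $R$-equivalent points lie on a single rational curve. Applying $y$ to such a curve shows that the choice of $p'$ does not matter. Choosing $p'$ in the domains of two maps at once shows that $\ev_p$ is a homomorphism. Choosing $p'$ so that a given homotopy is defined at $(p',0)$ and $(p',1)$ shows that it is constant on homotopy classes. The last assertion holds because $(\omega,p)$ is $R$-equivalent to $(0,p)$.
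\end{proof}

\section{Reductions: passage to a torus and removal of poles}\label{sec:red}

In this section we define the objects of Theorem \ref{main} and bring an arbitrary $K$-point into a normal form.

\begin{constr}\label{constr}
Fix a character $\chi$ of $A$ with $\chi(w)=-1$, and put
\[
B=\ker\chi,\qquad T=T_\chi,\qquad\Lambda=\Lambda_\chi.
\]
By Proposition \ref{lattice}(b), the subgroup $TP\subset H$ is a semidirect product. It contains $\Gamma=B\times P$. Let $\sigma$ generate a group of order $2$, and put
\[
\Pi=P\times\langle\sigma\rangle,\qquad\Delta=TP\times\langle\sigma\rangle=T\rtimes\Pi.
\]
The group $\Delta$ acts on $H$ by conjugation through $TP$. It acts on
\[
Y=Tx\times Tx,
\]
where $TP$ acts by conjugation and $\sigma$ exchanges the factors. We identify $(a_1x,a_2x)\in Y$ with $(a_1,a_2)\in T^2$. Then $\Gamma$ and $\Pi$ act by automorphisms of the torus $T^2$, while $u\in T$ multiplies both coordinates by $(1-x)(u)$.

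Let $W_0$ be a faithful representation of $\Delta$, let $\Delta$ act on $W=\End(W_0)$ by left multiplication, and put $X=W\times Y$. The open subset $\mathrm{GL}(W_0)\times Y$ is a $\Delta$-torsor over its quotient. We set
\[
K=k(X)^\Delta,\qquad L=k(X)^{TP},
\]
and we let $G$ be the $K$-group obtained by twisting $H$. The extension $L/K$ is quadratic with group $\langle\sigma\rangle$, and
\[
G(K)=H(k(X))^\Delta\subset G(L)=H(k(X))^{TP}.
\]
The two projections $X\to Tx\subset H$ are conjugate points $g$ and $\bar g$ of $G(L)$.
\end{constr}

\begin{lemma}\label{aniso}
The group $G$ is anisotropic over $K$.
\end{lemma}

\begin{proof}
We use the going-down theorem of Reichstein--Youssin and Koll\'ar--Szab\'o \cite[Prop.~A.2]{RY00}: if a finite abelian group of order invertible in $k$ fixes a smooth point of an irreducible variety, then it has a fixed point on every projective variety that receives an equivariant rational map from it. A proper parabolic subgroup of $G$ would give an equivariant rational map $X\dashrightarrow H/Q$, with $Q$ a proper parabolic subgroup of $H$. The group $A$ fixes the point $(0,1,1)$ of $X=W\times T^2$, so it would fix a point of $H/Q$. This contradicts Lemma \ref{centr}(a).
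\end{proof}

\begin{prop}\label{totorus}
Every $y\in G(K)$ is $R$-equivalent to a point of $G(K)$ of the form $\eta z$, where $\eta\colon X\dashrightarrow T$ is a rational map and $z\in Z_H(B)$ is constant.
\end{prop}

\begin{proof}
By Lemma \ref{aniso} and the Bruhat--Tits--Rousseau theorem, in the form proved in \cite[\S3]{Guo22}, we have $G(K(\!(s)\!))=G(K[\![s]\!])$. So every element of $G(K(s))$ is regular at $s=0$.

The group $B$ is central in $\Delta$ and acts trivially on $Y$. Its weight spaces $W_\psi\subset W$ are therefore stable under $\Delta$. Let $\rho_\psi(s)$ multiply $W_\psi$ by $s$ and fix the other weight spaces. Then
\[
h(\omega,p,s)=y(\rho_\psi(s)\omega,p)
\]
is an element of $G(K(s))$ with value $y$ at $s=1$. Its value $y'$ at $s=0$ is $R$-equivalent to $y$. The identity $h(\rho_\psi(c)\omega,p,s)=h(\omega,p,cs)$ shows that $y'$ is invariant under $\rho_\psi(k^\times)$. If $y$ is invariant under $\rho_{\psi'}(k^\times)$ for another $\psi'$, then so is $y'$.

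Treating the weights one after another, we may assume that $y$ is invariant under all these scalings, and hence under the action of $B$ on $X$. By equivariance, $y$ then takes values in $Z_H(B)$. As $X$ is irreducible, it takes values in a single component $Tz$.
\end{proof}

For $y=\eta z\in G(K)$, the component $Tz$ is stable under $\Delta$, and $\eta$ is equivariant up to constant factors in $T$. Hence $\dv(\eta)=\sum_D\lambda_D\otimes D$ satisfies
\begin{equation}\label{divinv}
\lambda_{\delta D}=\delta\lambda_D\qquad\text{for all $\delta\in\Delta$.}
\end{equation}
Since $T$ is connected, it stabilizes each of the finitely many $D$ with $\lambda_D\neq0$.

\begin{prop}\label{poles}
In Proposition \ref{totorus}, we may arrange that $\dv(\eta)$ is pulled back from $W$.
\end{prop}

\begin{proof}
Let $Y'=T^2$. We let $T$ act on it by diagonal translation, $P$ by conjugation, and $\sigma$ by exchanging the factors. By Proposition \ref{lattice}(a), the map
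\[
\pi=(1-x,1-x)\colon Y'\to Y
\]
is a $\Delta$-equivariant \'etale Galois covering with group $B^2$. The group $B^2\rtimes\Delta$, in which $\Delta$ acts on $B^2$ through $\langle\sigma\rangle$, acts freely on $\mathrm{GL}(W_0)\times Y'$. By Hilbert's Theorem 90, each character of a closed subgroup of $B^2\rtimes\Delta$ is the character of a nonzero eigenvector in $k(W\times Y')$. The same holds for closed subgroups of $\Delta$ and the field $k(W)$.

Fix a prime divisor $D$ with $\lambda=\lambda_D\ne0$. Its stabilizer in $\Delta$ is $T\rtimes S$ for a subgroup $S\subset\Pi$. By \eqref{divinv}, the group $S$ fixes $\lambda$, so $w\notin S$. The ring $k[X]$ is factorial, with unit group $k^\times\times M$, where $M$ is the character lattice of $T^2$. Let $\phi\in k[X]$ be an equation of $D$. It is an eigenvector of the connected group $T$, and the units $\gamma\phi/\phi$ for $\gamma\in S$ define a class in $H^1(S,M)$.

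The $\Pi$-module $M$ is induced from the $P$-module $\Lambda$. By Shapiro's lemma, $H^1(S,M)$ is a sum of copies of $H^1(S\cap P,\Lambda)$. On characters, $\pi^*$ is given by the adjoint $1+x=x(1-x)$ of $1-x$. So it kills our class by Proposition \ref{lattice}(c). This means that there is a character $\beta$ of $Y'$ such that
\[
\phi'=\beta\cdot\pi^*\phi\in k[W\times Y']
\]
is an eigenvector of $T\rtimes S$.

The function $\phi'$ is also an eigenvector of $B^2$, so the corresponding character of $B^2$ is $S$-invariant. It is invariant under $S'=S\times\langle w\rangle$ as well, because $w$ acts trivially on $B^2$. We can therefore choose
\begin{itemize}
\item $\psi\in k(W\times Y')^\times$, invariant under $T\rtimes S'$, on which $B^2$ acts as on $\phi'$;
\item $c\in k(W)^\times$, on which $T\rtimes S$ acts as on $\phi'$.
\end{itemize}
The quotient $\rho=\phi'/(\psi c)$ is invariant under $B^2$ and under $T\rtimes S$. So it is a $(T\rtimes S)$-invariant rational function on $X$, and
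\[
\dv(\rho)=D-D'-\dv(c),
\]
where $D'$ is the divisor on $X$ whose pullback to $W\times Y'$ is $\dv(\psi)$. The divisor $D'$ is $S'$-invariant.

Now consider
\[
\textstyle r=\prod_{\gamma\in\Pi/S}(\gamma\lambda)\circ(\gamma\rho)\colon X\dashrightarrow T.
\]
This map is $\Delta$-equivariant. Replacing $\rho$ by $1-s+s\rho$ shows that it is homotopic to $1$. In $\dv(r)$, the terms $\gamma\lambda\otimes\gamma D'$ for the distinct cosets $\gamma S$ and $\gamma wS$ cancel, since $w\lambda=-\lambda$ and $wD'=D'$. Thus $\dv(r)$ is the sum of $\sum_{\gamma\in\Pi/S}\gamma\lambda\otimes\gamma D$ and a divisor pulled back from $W$. We divide $\eta$ by one such $r$ for each $\Pi$-orbit in the support of the original divisor $\dv(\eta)$.
\end{proof}

\section{The case without poles}\label{sec:final}

It remains to study the normal forms given by Proposition \ref{poles}.

\begin{prop}\label{linear}
Let $y=\eta z\in G(K)$, with $\dv(\eta)$ pulled back from $W$. Then
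\[
y(\omega,a_1,a_2)=\eta_0(\omega)\,\theta(a_1a_2)\,z
\]
for a rational map $\eta_0\colon W\dashrightarrow T$ and an endomorphism $\theta\in(1+x)\bZ[x]$ of $T$.
\end{prop}

\begin{proof}
For each character $\mu$ of $T$, the function $\mu\circ\eta$ is a unit of $k(W)[T^2]$. Hence
\[
\eta(\omega,a_1,a_2)=\eta_0(\omega)\,\theta_1(a_1)\,\theta_2(a_2)
\]
with unique $\theta_1,\theta_2\in\End(T)$. Equivariance under $\sigma$ gives $\theta_1=\theta_2=:\theta$. Equivariance under $P$ gives $\theta\in\End_P(\Lambda)=\bZ[x]$. The element $z$ normalizes $T$ and the component $Tz$ is stable under $P$, so $z$ acts on $\Lambda$ by a unit $\zeta\in\{\pm1,\pm x\}$ of $\bZ[x]$.

For $u\in T$, we have $uyu^{-1}=(1-\zeta)(u)\,y$. Equivariance under $T$ therefore reads
\[
\eta_0(u\omega)=\tau(u)\,\eta_0(\omega),\qquad\text{where}\quad\tau=1-\zeta-2(1-x)\theta.
\]

We compute $\tau$ in a second way. Write $\dv(\eta_0)=\sum_D\lambda_D\otimes D$, omitting zero terms. Each $D\subset W$ is $T$-stable, so it has an equation $\phi_D\in k[W]$ with $\phi_D(u\omega)=\mu_D(u)\phi_D(\omega)$ for a character $\mu_D$. The units of $k[W]$ are constant. Hence $\mu_{\gamma D}=\gamma\mu_D$ for $\gamma\in P$, and $\eta_0$ equals $\prod_D\lambda_D\circ\phi_D$ up to a constant. It follows that
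\[
\textstyle\tau=\sum_D\lambda_D\otimes\mu_D.
\]
By \eqref{divinv}, the stabilizer of $D$ in $P$ fixes $\lambda_D\neq0$, so it does not contain $w$. Grouping the terms into $P$-orbits and applying Proposition \ref{lattice}(d), we obtain $\tau\in4\bZ[x]$.

Since $4=2(1-x)(1+x)$, the element $1-\zeta\in\{0,2,1\pm x\}$ is divisible by $2(1-x)$. So $\zeta=1$. Then $2(1-x)\theta\in4\bZ[x]$, which says that $\theta\in(1+x)\bZ[x]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k$ be an algebraic closure of $k_0$, and take $K$, $L$, $G$ and $g$ from Construction \ref{constr}. Choose $b\in B$ with $b\neq1$. As $w\notin B$, there is a character $\varepsilon\colon Z_H(\Gamma)/\langle w\rangle\to\{\pm1\}$ with $\varepsilon(b)=-1$. The points $(b,1)$ and $(1,1)$ of $Y=T^2$ are fixed by $\Gamma$, and $G(L)\subset H(k(X))^\Gamma$. By Proposition \ref{ev}, the formula
\[
\Theta(y)=\varepsilon\bigl(\ev_{(b,1)}(y)\,\ev_{(1,1)}(y)^{-1}\bigr)
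\]
defines a homomorphism $G(L)/R\to\{\pm1\}$.

The point $g\bar g$ is the morphism $(\omega,a_1,a_2)\mapsto a_1xa_2x$. Its values over $(b,1)$ and $(1,1)$ are $bw$ and $w$. By Theorem \ref{sp}, we get $\Theta(g\bar g)=\varepsilon(b)=-1$.

Now let $y\in G(K)$. To compute $\Theta(y)$, we may assume by Propositions \ref{totorus} and \ref{poles} that $y$ is as in Proposition \ref{linear}. Since $x$ centralizes $b$, we have $(1+x)(b)=b^2=1$, and so $\theta(b)=1$. Thus $y(\omega,b,1)=y(\omega,1,1)$ wherever $\eta_0$ is defined. As $W(E)^\Gamma$ is Zariski dense in $W_E$, this gives $\Theta(y)=1$.

Finally, Construction \ref{constr} descends to a finite extension of $k_0$. This yields $K'$, $L'$, $G'$ and $g\in G'(L')$, with $K'$ finitely generated over $k_0$. The composite of $\Theta$ with $G'(L')/R\to G(L)/R$ has the required properties.
\end{proof}

\begin{rem}
It matters that $T$ acts on $W$. After twisting, $Tx$ becomes a torsor under a maximal $K$-torus of $G$. If this torsor had a $K$-point $z$, we could write $g=az$ with $a$ an $L$-point of the torus. Modulo commutators, $g\bar g$ would then equal the $K$-point $a\bar az^2$. The integer $4$ in Proposition \ref{lattice}(d) is also needed in full: divisibility of $\tau$ by $2(1-x)$ alone would impose no condition on $\theta$.
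\end{rem}

\begin{rem}
The proof uses anisotropy, so it says nothing about Whitehead groups of isotropic groups. It does not cover characteristic $2$ or the types $E_6$ and $E_7$, and it does not decide whether $G(K)/R$ is always abelian.
\end{rem}

\section{Zero-cycles and $\bA^1$-connected components}\label{sec:appl}

Let $K$, $L$, $G$, $g$ and $\Theta$ be as in Theorem \ref{main}, and let $\sigma$ generate $\mathrm{Gal}(L/K)$. We first record that the formulas (i)--(iv) of the introduction have no analogue in type $E_8$.

\begin{cor}\label{noformula}
Let $M_K$ be an abelian group and $M_L$ a $\mathrm{Gal}(L/K)$-module, with homomorphisms $\res\colon M_K\to M_L$ and $\cores\colon M_L\to M_K$ such that $\res\circ\cores=1+\sigma$. There is no pair of homomorphisms
\[
\alpha_K\colon G(K)/R\to M_K\qquad\text{and}\qquad\alpha_L\colon G(L)/R\to M_L,
\]
compatible with restriction and with $\sigma$, such that $\alpha_K$ is surjective and $\alpha_L$ is injective.
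\end{cor}

\begin{proof}
Otherwise choose $y\in G(K)$ with $\alpha_K(y)=\cores(\alpha_L(g))$. Then $\alpha_L(y)=(1+\sigma)\alpha_L(g)=\alpha_L(g\bar g)$. So $y$ and $g\bar g$ are $R$-equivalent over $L$, contrary to Theorem \ref{main}.
\end{proof}

For example, let $\ov G$ be a smooth projective compactification of $G$, and let $A_0$ denote the Chow group of zero-cycles of degree zero. The map $y\mapsto[y]-[1]$, studied for tori in \cite{Mer08}, cannot give group isomorphisms $G(K)/R\simeq A_0(\ov G)$ and $G(L)/R\simeq A_0(\ov G_L)$ simultaneously.

\begin{cor}
If $\operatorname{char}K=0$, then the sheaf of groups $\pi_0^{\bA^1}(G)$ on smooth $K$-schemes does not underlie a presheaf with transfers.
\end{cor}

\begin{proof}
The group $G$ is anisotropic by Lemma \ref{aniso}. For an anisotropic, absolutely almost simple, simply connected group in characteristic $0$, Balwe and Sawant \cite{BS15} proved that the natural map induces $G(K')/R\simeq\pi_0^{\bA^1}(G)(K')$ for field extensions $K'/K$. The transfer along $L/K$ would contradict Corollary \ref{noformula}.
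\end{proof}

Norms of points of $K$-tori always exist, so one might hope to reduce questions about $G(L)$ to such points. This is not possible either.

\begin{cor}
There is a subgroup of index $2$ in $G(L)$ that contains all $R$-trivial points, the group $G(K)$, and the groups $S(L)$ for all $K$-tori $S\subset G$.
\end{cor}

\begin{proof}
Take the kernel of the homomorphism $y\mapsto\Theta(y)\Theta(\bar y)$, which is nontrivial on $g$. It contains the $R$-trivial points. If $y$ lies in $G(K)$ or in $S(L)$, then $y\bar y\in G(K)$, so $y$ lies in the kernel too.
\end{proof}

\begin{thebibliography}{CTS77}

\bibitem[Ale74]{Ale74} A. V. Alekseevski\u{\i}, \emph{Finite commutative Jordan subgroups of complex simple Lie groups}, Funct. Anal. Appl. \textbf{8} (1974), 277--279.

\bibitem[BK05]{BK05} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

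\bibitem[BM02]{BM02} P. Barquero and A. Merkurjev, \emph{Norm principle for reductive algebraic groups}, in: Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002, 123--137.

\bibitem[BS15]{BS15} C. Balwe and A. Sawant, \emph{$R$-equivalence and $\bA^1$-connectedness in anisotropic groups}, Int. Math. Res. Not. (2015), 11816--11827.

\bibitem[\v{C}es26]{Ces26} K. \v{C}esnavi\v{c}ius, \emph{Kneser--Tits over fields of cohomological dimension $\le2$}, with an appendix by A. Bouthier and F. Scavia, arXiv:2611.27803.

\bibitem[CM98]{CM98} V. Chernousov and A. Merkurjev, \emph{$R$-equivalence and special unitary groups}, J. Algebra \textbf{209} (1998), 175--198.

\bibitem[CM01]{CM01} V. Chernousov and A. Merkurjev, \emph{$R$-equivalence in spinor groups}, J. Amer. Math. Soc. \textbf{14} (2001), 509--534.

\bibitem[CS99]{CS99} J. H. Conway and N. J. A. Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.

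\bibitem[CTS77]{CTS77} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 175--229.

\bibitem[Gil97]{Gil97} P. Gille, \emph{La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global}, Publ. Math. IH\'ES \textbf{86} (1997), 199--235.

\bibitem[Gil09]{Gil09} P. Gille, \emph{Le probl\`eme de Kneser--Tits}, Ast\'erisque \textbf{326} (2009), 39--81.

\bibitem[Guo22]{Guo22} N. Guo, \emph{The Grothendieck--Serre conjecture over semilocal Dedekind rings}, Transform. Groups \textbf{27} (2022), 897--917.

\bibitem[Mer96]{Mer96} A. Merkurjev, \emph{A norm principle for algebraic groups}, St. Petersburg Math. J. \textbf{7} (1996), 243--264.

\bibitem[Mer08]{Mer08} A. Merkurjev, \emph{$R$-equivalence on three-dimensional tori and zero-cycles}, Algebra Number Theory \textbf{2} (2008), 69--89.

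\bibitem[Pla76]{Pla76} V. P. Platonov, \emph{The Tannaka--Artin problem and reduced $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976), 227--261.

\bibitem[PY02]{PY02} G. Prasad and J.-K. Yu, \emph{On finite group actions on reductive groups and buildings}, Invent. Math. \textbf{147} (2002), 545--560.

\bibitem[RY00]{RY00} Z. Reichstein and B. Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, with an appendix by J. Koll\'ar and E. Szab\'o, Canad. J. Math. \textbf{52} (2000), 1018--1056.

\bibitem[Sca26]{Sca26} F. Scavia, \emph{The norm principle for extended Clifford groups}, arXiv:2609.30607.

\bibitem[Ste68]{Ste68} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem[Tho76]{Tho76} J. G. Thompson, \emph{A conjugacy theorem for $E_8$}, J. Algebra \textbf{38} (1976), 525--530.

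\bibitem[Vos98]{Vos98} V. E. Voskresenski\u{\i}, \emph{Algebraic groups and their birational invariants}, Transl. Math. Monogr. 179, Amer. Math. Soc., 1998.

\end{thebibliography}

\end{document}
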